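# Almost Sure Localization of the Vertex-Reinforced Random Walk on the Square Lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** The vertex-reinforced random walk moves to a neighboring site with probability proportional to one plus the number of earlier visits to that site. Volkov conjectured in 2001 that on graphs of bounded degree it almost surely visits only finitely many sites. This is known for $\mathbb Z$ and for trees, while for $\mathbb Z^d$, $d\ge2$, localization has been established only with positive probability. We prove the conjecture for $\mathbb Z^2$ and give a polynomial tail bound for the radius of the range. To do this, we embed the visit count of each site into a linear birth process. Given the limits of these processes, the walk moves on a smoothly varying electrical network. We combine a drift inequality for the Green function of this network with pathwise comparisons between nearby sites. Dimensions three and higher remain open.

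## 1. Introduction.

The vertex-reinforced random walk (VRRW) of Pemantle (1992) is a basic model of a process attracted to its own past. As in preferential attachment, a site is chosen with probability proportional to a count that the choice itself increases. Here, however, only the neighbors of the current position compete. The central question is whether the reinforcement confines the walk to a finite set; see Pemantle (2007) for a survey.

On $\mathbb Z$, Pemantle and Volkov (1999) proved that the range is almost surely finite, and Tarrès (2004) showed that exactly five sites are visited infinitely often. Volkov (2001) proved localization with positive probability on a large class of graphs that includes $\mathbb Z^d$. He obtained probability one for trees of bounded degree and conjectured it for all graphs of bounded degree. Benaïm and Tarrès (2011) related the possible traps to the stable equilibria of a replicator equation. For sufficiently strong superlinear reinforcement, almost sure localization was proved by Cotar and Thacker (2017). To our knowledge, the linear case has remained open on $\mathbb Z^d$ for every $d\ge 2$. This paper settles $d=2$.

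The difficulty is that a walk reaching new territory may have very large counts just behind it, and then its chance of being trapped there is tiny. In the plane it can go back and try again anywhere along the boundary of its range.

Our starting point is the method used by Wang and Resnick (2017) for preferential attachment. They give each node its own birth process, and use the mixed Poisson representation of birth processes to describe a count by an exponential and one random limit. We do the same for the visit counts. Embeddings of this type go back to Athreya and Karlin (1968) and to Rubin's construction (Davis, 1990). They were used for the VRRW by Tarrès (2011) and Basdevant et al. (2014), and Sabot and Tarrès (2015) applied the mixed Poisson representation to the edge-reinforced walk. Comparing two sites with a common neighbor is the main device of Pemantle and Volkov (1999), and our Lemma 4.4 is a pathwise form of it. The new ingredients are the Green function estimates of Section 4.3 and the planar arguments of Section 5.

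After some background on electrical networks, Section 2 gives the model and the main theorem. Section 3 collects facts about linear birth processes. Section 4 constructs the embedding and derives its properties. Section 5 proves localization, and Section 6 discusses higher dimensions.

### 1.1 Background

We write $x\sim y$ for neighbors in $\mathbb Z^2$, measure distance by $\|\cdot\|_1$, and set $Q_k=\{-k,\dots,k\}^2$. The constants $c$, $C$ and those implied by $O(\cdot)$ are absolute.

Let $\Lambda\subset\mathbb Z^2$ be finite and connected, with weights $w_x>0$. Define
$$
(Mf)(x)=w_xf(x)+\sum_{y\in\Lambda,\,y\sim x}w_xw_y\bigl(f(x)-f(y)\bigr),\qquad G=M^{-1}.
$$
The matrix $G$ is symmetric with positive entries. Since $M\mathbf 1=w$,
$$
\sum_yG(x,y)w_y=1,\qquad G(x,y)\le 1/w_x. \tag{1.1}
$$
For $f=G(x,\cdot)$ and $\theta>0$, summing $Mf=\mathbf 1_{\{x\}}$ over $\{f>\theta\}$ gives
$$
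\sum_{y\sim v:\ f(y)>\theta\ge f(v)}w_yw_v\bigl(f(y)-f(v)\bigr)\le1. \tag{1.2}
$$
Call $w_uw_v$, for edges $uv$, and $w_u$, for sites $u$, the *conductances*. By the matrix-tree theorem (Chaiken, 1982), $G(x,y)$ is a ratio of two polynomials in the conductances. Both have nonnegative coefficients and degree at most one in each conductance.

## 2. The Vertex-Reinforced Random Walk.

### 2.1 Model setup.

Let $X_0=0$ and $Z_n(x)=1+\sum_{m=1}^n\mathbf 1_{\{X_m=x\}}$. The VRRW on $\mathbb Z^2$ is defined by
$$
\mathbf P(X_{n+1}=y\mid X_0,\dots,X_n)=\frac{Z_n(y)}{\sum_{v\sim X_n}Z_n(v)},\qquad y\sim X_n.
$$

### 2.2 Localization.

We use one earlier result about this walk.

**Theorem 2.1** (Volkov, 2001). *With positive probability, the VRRW on $\mathbb Z^2$ visits only finitely many sites.*

Our main result is the following.

**Theorem 2.2.** *There is $c>0$ such that, for all large $N$,*
$$
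\mathbf P\Bigl(\sup_n\|X_n\|_1>N+3\Bigr)\le N^{-c}.
$$
*In particular, the VRRW on $\mathbb Z^2$ almost surely visits only finitely many sites.*

## 3. Preliminaries: Linear Birth Processes.

Let $\{Y(s):s\ge0\}$ jump from $j$ to $j+1$ at rate $j$, with $Y(0)=a\in\{1,2,\dots\}$. By Kendall (1966), or Resnick (1992, Theorem 5.11.4), we may write
$$
Y(s)=a+\Pi\bigl(W(e^s-1)\bigr), \tag{3.1}
$$
where $\Pi$ is a unit rate Poisson process and $W$ is an independent $\mathrm{Gamma}(a,1)$ variable. The martingale $e^{-s}Y(s)$ converges to $W$ almost surely and in $L^1$.

**Lemma 3.1.** *Let $Y(0)=1$, let $E_1,E_2,\dots$ be iid unit exponential variables, and let $b\ge1$. Each of the following fails with probability at most $Ce^{-b}$.*

*(R1) $|\log Y(s)-s|\le b$ for all $s\ge0$, and $Y(e^{-b})=1$.*

*(R2) $E_1+\dots+E_j\le e^bj$ for all $j\ge1$.*

*Proof.* Doob's inequality gives the upper bound in (R1). Applied to the reverse martingale of averages, it also gives (R2). The first jump of $Y$ occurs by time $e^{-b}$ with probability at most $e^{-b}$.

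Let $\sigma$ be the first time that $e^{-s}Y(s)\le e^{-b}$. On $\{\sigma<\infty\}$ the conditional mean of $W$ at time $\sigma$ is at most $e^{-b}$. Hence $\mathbf P(\sigma<\infty)\le2\mathbf P(W\le2e^{-b})\le4e^{-b}$. ∎

## 4. Embedding Process.

### 4.1 Embedding.

Give each site $x$ an independent birth process $Y_x$ with $Y_x(0)=1$ and limit $W_x$. A walker $X(t)$ starts at the origin. The process $Y_x$ runs only while the walker is at a neighbor of $x$, and when it jumps the walker moves to $x$. Set
$$
T_x(t)=\int_0^t\mathbf 1_{\{X(u)=x\}}\,du,\qquad S_x(t)=\sum_{y\sim x}T_y(t),
$$
$$
Z_x(t)=Y_x(S_x(t)),\qquad w_x(t)=W_xe^{S_x(t)}.
$$
We call $S_x(t)\le t$ the *level* of $x$ and $w_x(t)$ its *weight*. There is no explosion while the walker stays in a finite set.

Let $E_{x,j}$ be the length of the $j$-th stay at $x$, multiplied by the value of $\sum_{y\sim x}Z_y$ during that stay. If there are only finitely many stays, complete the sequence with independent unit exponential variables.

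**Theorem 4.1.** *(a) The jump chain of $X(\cdot)$ is the VRRW. The $E_{x,j}$ are iid unit exponential variables, independent of the jump chain.*

*(b) Given $\{W_x\}$, the walker jumps to each neighbor $y$ at rate $w_y(t)$.*

*Proof.* By lack of memory, the walker jumps to a neighbor $y$ at rate $Z_y(t)$, and these rates are constant between jumps. This gives (a). By (3.1), given $W_y$ the jumps of $Y_y$ form a Poisson process of intensity $W_ye^s\,ds$. This gives (b). ∎

Changing finitely many initial counts to other positive integers replaces the corresponding $W_x$ by Gamma variables, so the law of the walk is replaced by an equivalent one. In particular, almost sure localization does not depend on whether the visit at time $0$ is counted.

**Lemma 4.2.** *There are $r\ge1$ and $p_0>0$ with the following property. If $X_n=o$ and $Z_n\le3$ on $o+Q_r$, then with conditional probability at least $p_0$ the walk stays in $o+Q_{r-1}$ forever.*

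*Proof.* By Theorem 2.1, for some $r$ the walk stays in $Q_{r-1}$ with positive probability. This probability depends only on the initial counts in $Q_r$. By the equivalence just noted, it is positive for each of the finitely many choices of counts in $\{1,2,3\}$. ∎

### 4.2 Pathwise properties.

A site $x$ is *$b$-regular* if $Y_x$ satisfies (R1) and $(E_{x,j})_j$ satisfies (R2). In that case $|\log W_x|\le b$. In this subsection, all sites mentioned and all their neighbors are assumed $b$-regular.

**Lemma 4.3.** *Let $y\sim x$ and $s\le t$.*

*(i) $\int_0^te^{S_y}\,dT_x\le e^{3b+S_x(t)}$.*

*(ii) If $T_x(t)\ge T_x(s)+1$, then $S_y(s)+T_x(t)-T_x(s)\le S_x(t)+3b+1$.*

*(iii) $T_x(t)-T_x(s)\le S_x(t)-S_x(s)+6b+3$. In particular, $T_x\le S_x+6b+3$.*

*Proof.* At most $Z_x(t)$ stays at $x$ have begun by time $t$. Thus
$$
\int_0^te^{S_y}dT_x\le e^b\int_0^tZ_y\,dT_x\le e^{2b}Z_x(t)\le e^{3b+S_x(t)},
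$$
which is (i).

Put $\delta=T_x(t)-T_x(s)$. Since $S_y$ increases at least as fast as $T_x$, the integral in (i) is at least $e^{S_y(s)}(e^\delta-1)$. This gives (ii).

Exchanging $x$ and $y$ in (i), we get
$$
e^{S_x(s)}-1=\sum_{y\sim x}\int_0^se^{S_x}dT_y\le\sum_{y\sim x}e^{3b+S_y(s)}.
$$
So some neighbor has $S_y(s)\ge S_x(s)-3b-2$. Using this neighbor in (ii) gives (iii) when $\delta\ge1$, and (iii) is trivial otherwise. ∎

**Lemma 4.4.** *Let $P$ be a set of one or two common neighbors of distinct sites $y$ and $z$, and put $U=\sum_{x\in P}T_x$. Let $s\le t$ and $\rho=S_y(t)-U(t)$, and suppose that*
$$
S_z(s)-U(s)\ge\rho+g.
$$
*If $s'\in[s,t]$ and $U(s')\ge U(s)+1$, then*
$$
T_y(t)-T_y(s')\le e^{6b+3-g}\bigl(S_y(t)+1\bigr). \tag{4.1}
$$
*In every case,*
$$
T_y(t)-T_y(s)\le\rho+O(b)+e^{6b+3-g}(t+1). \tag{4.2}
$$

*Proof.* Both $S_z-U$ and $S_y-U$ are nondecreasing. For $u\in[s',t]$, Lemma 4.3(i) gives
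$$
\sum_{x\in P}e^{3b+S_x(u)}\ge\int_s^ue^{S_z}dU\ge e^{\rho+g}\bigl(e^{U(u)}-e^{U(s)}\bigr)\ge\tfrac12e^{g+S_y(u)}.
$$
Let $[u_1,u_2]\subset[s',t]$ be an interval on which $S_y$ increases by at most one. The last display and Lemma 4.3(i) at $y$ give
$$
\tfrac12e^{g-3b+S_y(u_1)}\bigl(T_y(u_2)-T_y(u_1)\bigr)\le\sum_{x\in P}\int_0^{u_2}e^{S_x}dT_y\le2e^{3b+S_y(u_1)+1}.
$$
At most $S_y(t)+1$ such intervals cover $[s',t]$, which proves (4.1).

For (4.2), let $s'$ be the first time that $U=U(s)+1$, or $t$ if that is earlier. On $[s,s']$ the level $S_y$ increases by at most $1+\rho$. Apply Lemma 4.3(iii) there, and (4.1) afterwards. ∎

### 4.3 Green function estimates.

From now on $N$ is large, and
$$
\Lambda=Q_{2N},\qquad \beta=4\log N,\qquad b=\varepsilon\log N,\qquad t_0=N^6,\qquad h(t)=t/N^3.
$$
The small absolute constant $\varepsilon>0$ is fixed in Section 5.2. Note that $|\Lambda|\le25N^2$.

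Let $\zeta$ be the exit time from $Q_{2N-1}$. Let $\tau_N\le\zeta$ be the time at which the $N$-th distinct site is first visited. Let $\mathcal R$ be the event that all sites of $Q_{2N+1}$ are $\beta$-regular. By Lemma 3.1, $\mathbf P(\mathcal R^c)\le CN^{-2}$.

Write $G_t$ for the Green function of $\Lambda$ with weights $w_x(t)$. We work conditionally on $\{W_x\}$, with natural filtration $(\mathcal F_t)$.

**Lemma 4.5.** *Let $m_y>0$, $y\in\Lambda$, be locally Lipschitz functions of the weights with $\frac d{dt}\log m_y\le2$. Put*
$$
\Gamma(t)=\sum_yG_t(X(t),y)\,m_y(t),\qquad \phi(t)=\frac{m_{X(t)}(t)}{w_{X(t)}(t)}.
$$
*For bounded stopping times $\sigma\le\zeta$,*
$$
\mathbf E\int_0^\sigma\phi\,dt\le\Gamma(0)+23\,\mathbf E\int_0^\sigma\Gamma\,dt, \tag{4.3}
$$
$$
\mathbf E\Bigl[\int_\sigma^{(\sigma+2)\wedge\zeta}\phi\,dt\Bigm|\mathcal F_\sigma\Bigr]\le e^{46}\,\Gamma(\sigma). \tag{4.4}
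$$

*Proof.* Suppose the walker is at $x\in Q_{2N-1}$, and put $f=G_tm$. By Theorem 4.1(b) and $Mf=m$, the jumps contribute to $\Gamma$ the drift
$$
\sum_{y\sim x}w_y\bigl(f(y)-f(x)\bigr)=f(x)-m_x/w_x=\Gamma-\phi.
$$
Between jumps only the four weights adjacent to $x$ change. Hence at most $20$ conductances change, each growing at logarithmic rate one. By the matrix-tree formula, $\frac d{dt}\log G_t(x,y)\le20$.

The total drift of $\Gamma$ is therefore at most $23\Gamma-\phi$. All quantities are bounded on bounded time intervals. Dynkin's formula for $\Gamma(t)$ gives (4.3), and for $e^{-23t}\Gamma(t)$ it gives (4.4). ∎

The first consequence is that a walk which has spent a long time in $\Lambda$ spends almost all its further time at sites of high level.

**Proposition 4.6.** *With probability at least $1-C/N$, the event $\mathcal R$ occurs and*
$$
\int_t^{(t+1/2)\wedge\zeta}\frac{du}{w_{X(u)}(u)}\le e^{-4h(t)}\qquad\text{for all }t\in[t_0,\zeta). \tag{4.5}
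$$

*Proof.* Take $m\equiv1$, so that $\Gamma\le|\Lambda|/w_{X}$ by (1.1). For $x\in\Lambda$ and an integer $n\ge0$, let $\sigma$ be the first time in $[n,n+1]\cap[0,\zeta)$ at which the walker is at $x$, if there is one. Apply (4.4), Markov's inequality and a union bound. Outside an event of probability $C/N$,
$$
w_x(\sigma)\int_\sigma^{(\sigma+2)\wedge\zeta}\frac{du}{w_{X(u)}(u)}\le N^5(n+1)^2\qquad\text{for all }x,n.
$$
Write $\ell(s)=\log w_{X(s)}(s)$. A weight grows by a factor of at most $e$ in unit time, so
$$
\int_s^{(s+1)\wedge\zeta}e^{-\ell(u)}du\le eN^5(s+1)^2e^{-\ell(s)}\qquad\text{for all }s<\zeta. \tag{4.6}
$$

Assume (4.6) and $\mathcal R$. Fix $t\in[t_0,\zeta)$ and put $\kappa=\log(4eN^5(t+1)^2)$. Some site has local time at least $t/|\Lambda|$, so some $y\in\Lambda$ has $S_y(t)\ge t/|\Lambda|$. By (R1), $y$ has been visited. At the last arrival time $s_0\le t$ at $y$ we have $Z_y(s_0)=Z_y(t)$, and so $\ell(s_0)\ge t/|\Lambda|-3\beta$.

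As long as $s_i\le t-\frac12$, (4.6) provides $s_{i+1}\in[s_i+\frac14,s_i+\frac12]$ with $\ell(s_{i+1})\ge\ell(s_i)-\kappa$. The sequence ends at some $s_j\in(t-\frac12,t]$.

Weights never decrease, so $\ell(s_{i'})\ge\ell(s_i)$ whenever $i'>i$ and $X(s_{i'})=X(s_i)$. Erasing loops from $X(s_0),\dots,X(s_j)$ leaves at most $|\Lambda|$ steps. Therefore $\ell(s_j)\ge\ell(s_0)-|\Lambda|\kappa$.

By (4.6) at $s_j$, the integral in (4.5) is at most
$$
\exp\bigl(-t/|\Lambda|+3\beta+(|\Lambda|+1)\kappa\bigr).
$$
This is at most $e^{-4h(t)}$ for $t\ge N^6$ and large $N$. ∎

The second consequence is that few sites collect local time while a much heavier site is at distance two. Define
$$
m_y=\sum_{v,u\in\Lambda:\ y\sim v\sim u}\min\{w_yw_v,\ w_vw_u,\ w_u,\ N\}, \tag{4.7}
$$
and call $y$ *overshadowed* if $\int_0^{\tau_N\wedge t_0}(m_y/w_y)\,dT_y\ge e^b$.

**Proposition 4.7.** *With probability at least $1-Ce^{-b/2}\log^3N$, at most $Ne^{-b/2}$ sites are overshadowed.*

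*Proof.* We may assume that $W_x\ge N^{-4}$ on $\Lambda$, since this holds on $\mathcal R$. We claim that for the choice (4.7),
$$
\Gamma(t)\le\min\bigl\{C\log N,\ CN^3/w_{X(t)}(t)\bigr\}. \tag{4.8}
$$
The second bound follows from (1.1). For the first, put $f=G_t(X(t),\cdot)$, so that $f\le N^4$. We split the triples $(y,v,u)$ in $\Gamma=\sum_yf(y)m_y$ into three classes.

- Triples with $f(y)\le N^{-3}$ contribute at most $16|\Lambda|N^{-2}\le C$.
- A triple with $f(y)\le4f(u)$ contributes at most $4w_uf(u)$. By (1.1), these contribute at most $64$ in total.
- For each remaining triple, one of the edges $(p,q)\in\{(y,v),(v,u)\}$ has $f(p)\ge f(y)/2$ and $f(q)\le f(p)/2$. The triple then contributes at most $4w_pw_q(f(p)-f(q))$. Moreover, $f(q)\le\theta<f(p)$ for some power of two $\theta\in[N^{-3}/4,N^4]$.

There are $O(\log N)$ such values of $\theta$, and each edge lies in boundedly many triples. So (1.2) bounds the third class by $C\log N$, which proves (4.8).

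Let $\sigma$ be the minimum of $\tau_N\wedge t_0$ and the first time at which the walker has spent a total time $N\log^2N$ at sites of current weight at most $N^{10}$. By (4.8),
$$
\int_0^\sigma\Gamma\,dt\le CN\log^3N+CN^{-7}t_0.
$$
Hence (4.3) gives $\mathbf E\int_0^\sigma\phi\,dt\le CN\log^3N$.

On $\mathcal R$, Lemma 4.3(iii) shows that each site collects time $O(\log N)$ while its weight is at most $N^{10}$. At most $N$ sites are visited by time $\tau_N$, so $\sigma=\tau_N\wedge t_0$ on $\mathcal R$. Markov's inequality completes the proof. ∎

## 5. Localization.

### 5.1 Heuristics.

The following picture guides the proof and is not used in it. Suppose $z$ is adjacent to every active neighbor of $y$, and also to a site with local time $g$. Then $w_z$ exceeds $w_y$ by a factor of about $e^g$, so $y$ needs time about $e^g$ to collect one unit of local time.

Advancing into an unvisited block therefore exponentiates the level. Two such advances take the level from $\varepsilon\log N$ beyond every power of $N$. So a walk that enters a block before time $N^6$ must have been nearby at level $O(\varepsilon\log N)$, and then it had a chance of at least $N^{-1/2}$ of being trapped. This cannot be survived in order $N$ blocks. After time $N^6$, all levels that matter are so high that the same comparison stops the walk altogether.

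### 5.2 Entering an unvisited block

Let $\mathcal O_j$ be $Q_j$ with its four corners removed. For a set of sites $A$, write $\mathsf H(A,\Delta,L,t)$ for the statement
$$
x\in A,\quad u\le t,\quad T_x(u)\ge\Delta\quad\Longrightarrow\quad S_x(u)>L.
$$
In the next two lemmas, all sites within distance three of the sets considered are $b$-regular, and
$$
b\le\Delta\le4b,\qquad L'\ge L\ge C_0(b+\log L'). \tag{5.1}
$$
Here $C_0$ is a sufficiently large absolute constant. We call a site *big* when its local time is at least $L/60$.

**Lemma 5.1.** *Assume $\mathsf H(A,\Delta,L,t)$. Let $y\in A$ and $u\le t$ satisfy $T_y(u)\ge\Delta+1$ and $S_y(u)\le2L'$. Let $x$ be a neighbor of $y$ with the largest local time at time $u$. Then $x$ is big at time $u$. If $x\in A$, then so is a second neighbor of $y$.*

*Proof.* Since $S_y(u)>L$, the site $x$ is big. Suppose that $x\in A$ and that the other three neighbors are not big. Their total local time is then below $L/20$.

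Let $u'\le u$ be the first time that $T_y=\Delta+1$. Then $T_x(u')>19L/20$. Let $s<s'<u'$ be the first times that $T_x$ equals $\Delta$ and $\Delta+1$.

Since $S_x(s)>L$, some neighbor $z$ of $x$ has $T_z(s)\ge L/4$, and $z\ne y$ because $T_y(s)\le\Delta+1$. By Lemma 4.3(iii), $S_z(s)\ge L/4-O(b)$. Lemma 4.4 with $P=\{x\}$ and $g=L/10$, together with (5.1), gives $T_y(u')-T_y(s')<1$.

But $S_y(s')\le\Delta+1+L/20<L$, so $T_y(s')<\Delta$. This contradicts $T_y(u')=\Delta+1$. ∎

**Lemma 5.2.** *For $j\ge2$, the statement $\mathsf H(\mathcal O_{j+1},\Delta,L,t)$ implies $\mathsf H(\mathcal O_j,\Delta+3,L',t)$.*

*Proof.* Suppose not. Let $t_1\le t$ be the first time at which some $y\in\mathcal O_j$ has $T_y\ge\Delta+3$ and $S_y\le L'$. Let $u<t_1$ be the first time that $T_y=\Delta+2$. By the minimality of $t_1$ and Lemma 4.3(iii),
$$
v\in\mathcal O_j,\quad s\le u,\quad S_v(s)\le L'+O(b)\quad\Longrightarrow\quad T_v(s)=O(b). \tag{5.2}
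$$
By symmetry we may assume that the coordinates of $y$ satisfy $y_1\le y_2\le0$, so that $y_2\ge-j+1$. Put
$$
x=y-e_2,\qquad x'=y-e_1,\qquad z=y-e_1-e_2.
$$
Then $y+e_1$, $y+e_2$ and $x+e_1$ lie in $\mathcal O_j$, while $x$, $x'$, $z$ and $x-e_2$ lie in $\mathcal O_{j+1}$.

By Lemma 4.3(ii), the neighbors of $y$ have level at most $L'+O(b)$ at time $u$. By (5.2), $y+e_1$ and $y+e_2$ have local time $O(b)$ at time $u$. Lemma 5.1 now shows that both $x$ and $x'$ are big at time $u$.

Let $s<u$ be the first time that $T_x=\Delta+1$. Lemma 4.3(ii), applied to $x$ on $[s,u]$, shows that the neighbors of $x$ have level at most $L'+O(b)$ at time $s$. Thus $x+e_1$ is not big at time $s$, by (5.2), and neither is $y$. Lemma 5.1 applied to $x$ shows that $z$ is big at time $s$.

Next apply Lemma 5.1 to $z$ at time $s$. Its neighbor $x$ is not big, and $x'\in\mathcal O_{j+1}$. So some neighbor of $z$ other than $x$ and $x'$ is big. With $U=T_x+T_{x'}$, this gives
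$$
S_z(s)-U(s)\ge L/60.
$$

Let $s'<u$ be the first time that $U=U(s)+1$. At time $s'$, no neighbor of $y$ other than $x'$ is big, so $T_y(s')<\Delta+1$ by Lemma 5.1. Lemma 4.4 with $P=\{x,x'\}$ and $g=L/100$ gives $T_y(u)-T_y(s')<1$. This contradicts $T_y(u)=\Delta+2$. ∎

Take $r$ from Lemma 4.2, and put $k=r+10$ and $K=k+6$. We say that the discrete time $n$ is a *chance* for the site $o$ if both of the following hold:

- $Z_n\le2$ on $o+Q_r$;
- there is a self-avoiding path in $o+Q_K$ from $X_n$ to $o$ such that every neighbor of every site on it has $Z_n\le e^{C_1b}$.

Here $C_1$ is the absolute constant produced in the next proof.

After a chance, the walk follows this path and then stays in $o+Q_K$ forever with conditional probability at least $p_0(8e^{C_1b})^{-|Q_K|}$, by Lemma 4.2. We fix $\varepsilon$ so small that this bound is at least $N^{-1/2}$ for large $N$, and that $(2C_0+2)\varepsilon\le1$.

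**Proposition 5.3.** *Suppose $o$ is visited by time $\tau_N\wedge t_0$, and every site of $o+Q_K$ is $b$-regular and not overshadowed. Then some time is a chance for $o$.*

*Proof.* Use coordinates centered at $o$, and put $L_0=2C_0b$. Let $u^*$ be the first time the walker is in $Q_r$. We choose a time $s^*\le u^*$ as follows.

- If $\mathsf H(\mathcal O_{k+2},3b,L_0,u^*)$ holds, put $s^*=u^*$.
- Otherwise, let $t^*\le u^*$ be the first time at which some $q\in\mathcal O_{k+2}$ has $T_q=3b$ and $S_q\le L_0$. Let $s^*<t^*$ be the last time with $T_q=3b-1$. Then $X(s^*)=q$.

In both cases $Z\le2$ on $Q_r$ at time $s^*$, and $\mathsf H(\mathcal O_{k+2},3b,L_0,s^*)$ holds. Two applications of Lemma 5.2 give
$$
\mathsf H(\mathcal O_{k+1},3b+3,\log^2N,s^*)\qquad\text{and}\qquad\mathsf H(\mathcal O_k,3b+6,t_0,s^*). \tag{5.3}
$$
No level exceeds $t_0$ at time $s^*$, so $T_v(s^*)<3b+6$ for all $v\in\mathcal O_k$.

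By (R1), it suffices to find a path from $X(s^*)$ to the origin such that every site within distance two of it has local time $O(b)$ at time $s^*$. Sites within distance two of $Q_{k-2}$ lie in $\mathcal O_k$. In the first case, any path inside $Q_{k-2}$ will therefore do.

Consider the second case. We first show that
$$
T_v(s^*)=O(b)\qquad\text{whenever }\|v-q\|_1\le3. \tag{5.4}
$$
By Lemma 4.3(ii), $q$ and its neighbors have level $O(b)$ at time $s^*$. Suppose that $q\sim v\sim u$ and $S_u(s^*)\ge L_0+3b$. Then, throughout $[s^*,t^*]$,
$$
w_v\ge e^{2b-1},\qquad w_u/w_q\ge e^b,\qquad N/w_q\ge e^b.
$$
So $m_q/w_q\ge e^b$ while $T_q$ increases by one, and $q$ is overshadowed, contrary to assumption. Hence all sites within distance two of $q$ have level $O(b)$, which gives (5.4).

By symmetry assume $q_1\le q_2\le0$, so that $q_1\ge-k-2$ and $q_2\ge-k-1$. Follow the path
$$
q+(0,0),\ (1,0),\ (1,1),\ (2,1),\ (2,2),\ (3,2),\ (3,3),\ (4,3),
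$$
where each vector is added to $q$. It ends in $Q_{k-2}$. Continue inside $Q_{k-2}$ to the origin and erase any loops. A site within distance two of the displayed part is of one of three kinds:

- a site within distance three of $q$, which is covered by (5.4);
- a site $q+(i,j)$ with $2\le i\le6$, $1\le j\le5$ and $i+j\ge4$, which lies in $\mathcal O_k$;
- the site $p=q+(1,3)\in\mathcal O_{k+1}$.

Three neighbors of $p$ are of the first two kinds. The fourth, $q+(1,4)$, lies in $\mathcal O_{k+1}$. Apply Lemma 5.1 with the first statement of (5.3) and $L'=t_0$. It shows that $T_p(s^*)<3b+4$, since otherwise $p$ would have two neighbors with local time at least $(\log^2N)/60$. ∎

### 5.3 Slow growth of the range

**Proposition 5.4.** *There is $c>0$ such that $\mathbf P(\tau_N\le t_0)\le N^{-c}$ for all large $N$.*

*Proof.* Let $A_x$ be the event that the walker enters $x+Q_K$ by time $\tau_N$. This event is determined by the jump chain, so it is independent of $(E_{x,j})_j$. It is also independent of $Y_x$, which does not run before that entrance.

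At most $N|Q_K|$ of the events $A_x$ occur. By Lemma 3.1, the expected number of sites $x$ for which $A_x$ occurs and $x$ is not $b$-regular is at most $CNe^{-b}$.

Combine this with Markov's inequality and Propositions 4.7 and 5.3. Outside an event of probability $Ce^{-b/2}\log^3N$, the inequality $\tau_N\le t_0$ implies that at least $N/2$ sites have a chance.

Let $n_1$ be the first time that is a chance for some site, and let $o_1$ be such a site, chosen by a fixed rule. Recursively, let $n_{i+1}$ be the first time that is a chance for a site $o_{i+1}\notin\bigcup_{j\le i}(o_j+Q_{2K})$. If the walk stays in $o_i+Q_K$ after time $n_i$, then $n_{i+1}=\infty$. Hence
$$
\mathbf P(n_{i+1}<\infty\mid n_i<\infty)\le1-N^{-1/2}.
$$
If $N/2$ sites have a chance, then $n_i<\infty$ for all $i\le N/(2|Q_{2K}|)$. This has probability at most $e^{-c\sqrt N}$. Since $b=\varepsilon\log N$, the result follows. ∎

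### 5.4 Confinement of the walk

*Proof of Theorem 2.2.* By Propositions 4.6 and 5.4, it suffices to show that the walker never leaves $\{\|x\|_1\le N+3\}$ when $\mathcal R$, (4.5) and $\tau_N>t_0$ all hold. The argument is deterministic, and uses Section 4.2 with $\beta$ in place of $b$.

Put $h_0=h(t_0)=N^3$ and $\eta=e^{-\beta}/4$. Sites with $\|v\|_1\ge N$ have $T_v(t_0)=0$. Such a site is *touched* once $T_v\ge\eta$. It *becomes large* at the first time $t\ge t_0$ with $T_v(t)\ge h(t)/4$.

*Step 1.* If such a site $v$ is touched by time $t\le\zeta$, then
$$
S_v(s)>2h(s)\qquad\text{for some }s\in[t_0,t]. \tag{5.5}
$$
Otherwise, summing (4.5) over intervals of length $1/2$ would give
$$
T_v(t)\le C\sum_{n\ge0}e^{\beta-2h(t_0+n/2)}<\eta.
$$

Let $\tau$ be the first time that a site of norm $N+2$ becomes large. Up to time $\tau\wedge\zeta$, no site of norm at least $N+3$ is touched, because the first one would violate (5.5). So sites of norm at least $N+4$ have level at most $e^{-\beta}$, and by (R1) they are not visited.

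It remains to rule out $\tau<\infty$. Suppose that $\tau<\infty$. Then $\tau<\zeta$, and by symmetry the site that becomes large lies in $H_2$, where
$$
H_j=\{x:x_1+x_2=N+j\}.
$$
We consider only times up to $\tau$, so no site of $H_3$ is touched.

For $z\in H_0$, put $z^*=z+(1,1)\in H_2$. The sites $z$ and $z^*$ have the same two neighbors in $H_1$. Up to the time at which one of these two becomes large, (5.5) gives the following.

**(a)** The site $z^*$ is not touched.

**(b)** If $z$ is touched, then its two neighbors in $H_{-1}$ have total local time at least $3h_0/2$.

*Step 2.* Put $g_i=h_0/100-8i\beta$. At most $5N$ sites of $H_1$ can become large, and $g_i\ge1$ for $i\le5N$. We claim that when the $i$-th site of $H_1$ becomes large, both of its neighbors in $H_0$ have local time at least $g_i$.

Suppose the claim first fails for the $i$-th site $x$, at time $t$. Let $z,\bar z$ be the neighbors of $x$ in $H_0$, with $T_z(t)<g_i$.

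The other neighbor of $z$ in $H_1$ has not become large, since otherwise $T_z(t)\ge g_{i-1}$. By (a),
$$
T_z(t)+T_{z^*}(t)\le g_i+\eta. \tag{5.6}
$$
Let $x'$ be the other neighbor of $\bar z$ in $H_1$. Let $t'$ be the time at which $x'$ becomes large, or $t$ if that is earlier. By (a), $\bar z^*$ is not touched by time $t'$. We show that
$$
T_x(t')\le h(t')/20. \tag{5.7}
$$
If $\bar z$ is not touched by time $t'$, this follows from (5.6) and Lemma 4.3(iii).

Otherwise let $s\le t'$ be the time at which $\bar z$ is touched. By (5.6) and Lemma 4.3(iii), $T_x(s)\le g_i+O(\beta)$. By (b) and Lemma 4.3(iii), some neighbor $p\in H_{-1}$ of $\bar z$ has $S_p(s)\ge3h_0/4-O(\beta)$. Apply (4.2) to the pair $x,p$, with $P=\{\bar z\}$ and $g=h_0/2$. It gives
$$
T_x(t')\le2g_i+O(\beta)+e^{6\beta+3-h_0/2}(t'+1),
$$
which implies (5.7).

Since $x$ becomes large at time $t$, (5.7) forces $t'<t$. So $x'$ became large before $x$, and its neighbor in $H_0$ other than $\bar z$ has local time at least $g_{i-1}$ at time $t'$.

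Apply (4.2) to the pair $x,x'$ on $[t',t]$, with $P=\{\bar z,\bar z^*\}$. By (5.6), we may take $g=g_{i-1}-g_i-1=8\beta-1$. We obtain
$$
T_x(t)\le h(t')/20+g_i+O(\beta)+e^4N^{-8}(t+1)<h(t)/4.
$$
This contradiction proves the claim.

*Step 3.* Let $z^*\in H_2$ be the site that becomes large at time $\tau$, and let $P$ consist of its two neighbors in $H_1$. By (a), a site of $P$ becomes large before $\tau$. Let $t_1$ be the first time this happens, so that $T_{z^*}(t_1)\le\eta$.

By Step 2, $z$ is touched by time $t_1$. Hence (b) gives
$$
S_z(t_1)-\sum_{x\in P}T_x(t_1)\ge3h_0/2.
$$
The two neighbors of $z^*$ outside $P$ lie in $H_3$ and are not touched. Apply (4.2) to the pair $z^*,z$ on $[t_1,\tau]$, with $g=h_0$. It gives
$$
T_{z^*}(\tau)\le O(\beta)+e^{6\beta+3-h_0}(\tau+1)<h(\tau)/4.
$$
This contradicts the definition of $\tau$. Therefore $\tau=\infty$, and by Step 1 the walker never visits a site of norm $N+4$. ∎

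## 6. Concluding Remarks.

We have not optimized the exponent $c$ in Theorem 2.2. The estimates of Section 4 do not use planarity, apart from the values of constants and exponents.

Planarity enters in Section 5. A site of $\mathbb Z^2$ approached from a half-plane has at most two neighbors behind it, and these have a second common neighbor to which Lemma 4.4 applies. In $\mathbb Z^3$ the three sites $y-e_1$, $y-e_2$, $y-e_3$ have no common neighbor other than $y$. Our argument therefore does not prove the conjecture for $\mathbb Z^d$ with $d\ge3$, or for general graphs of bounded degree.
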